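\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{thmA}{Theorem \ref{ahlfors}}
\newtheorem*{thmB}{Theorem \ref{weyl}}
\newtheorem*{thmC}{Theorem \ref{growth}}
\newtheorem*{thmD}{Theorem \ref{class}}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbf{D}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\db}{\bar\partial}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\title{Eigenvalue Sequences of Two Dimensional\\ Double Layer Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

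\begin{abstract}
Let $K$ be the double layer potential of a simply connected plane region with $C^{1,\theta}$ boundary. We determine the size of its eigenvalues from the geometry. Up to constants, the number of eigenvalues above $\ve$ is $\log(1/\ve)$ times the least capacity of a set off which the boundary admits a quasiconformal reflection with dilatation of order $\ve$. This extends Ahlfors' inequality to all eigenvalues and gives its converse. We deduce an answer to the question of Miyanishi and Suzuki on which types of sequences occur. Up to constant factors in the values and the indices, a positive decreasing sequence $\mu_n$ is the sequence of eigenvalues, or of singular values, of such an operator if and only if it decays at least like a power of $n$ and $n^{-1}\log(1/\mu_n)$ is almost decreasing.
\end{abstract}

\section{Introduction and Results}

Let $\Omega\subset\mathbf{R}^2=\mathbf{C}$ be a bounded simply connected region whose boundary is a Lyapunov curve, that is, a curve of class $C^{1,\theta}$ for some $0<\theta<1$. Its double layer potential, or Neumann--Poincar\'e operator, is
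$$
(K\psi)(x)=\frac1\pi\int_{\partial\Omega}\psi(y)\,\nu_y\log\frac1{|x-y|}\,ds_y ,
$$
where $\nu_y$ is the outer normal derivative. This is a compact operator on $L^2(\partial\Omega)$. Apart from $-1$, its eigenvalues come in pairs $\pm\lambda_n$, where
$$
1>\lambda_1\ge\lambda_2\ge\cdots\ge0 ,
$$
and $\lambda_1=0$ only for a disc. We write $\alpha_1\ge\alpha_2\ge\cdots$ for the singular values of $K$ on $L^2(\partial\Omega)$, and put
$$
N(\ve)=\sharp\{n\mid\lambda_n>\ve\}.
$$
This paper deals with two questions:
\vspace{2mm}\par
(Q1) Which geometric quantity determines the growth of $N(\ve)$?
\par
(Q2) Which types of sequences arise as $(\lambda_n)$ or $(\alpha_n)$?
\vspace{2mm}\par
The second was posed by Miyanishi and Suzuki \cite{MS}, who proved that $\lambda_n$ and $\alpha_n$ are $o(n^{-k+3/2+\delta})$ on $C^k$ curves for every $\delta>0$. The exponent was improved in \cite{JL} and \cite{FKM}, and exponential decay on analytic curves was proved in \cite{AKM}. These are upper bounds. Membership in Schatten classes was studied in \cite{Jo}. Ammari and Colbrook \cite{AC} recently constructed isospectral regions, and recovered regions in certain finite dimensional families from their first eigenvalues. In three dimensions there is a Weyl law, and Miyanishi and Rozenblum \cite{MR} pointed out the lack of lower bounds and asymptotics in the plane.

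To answer (Q1) we use reflections which are allowed to be undefined on an exceptional set. Let $E\subset\Omega$ be compact and $0\le q<1$. A \emph{$q$-reflection off $E$} is a continuous injective map
$$
r:\overline\Omega\setminus E\to\hat{\mathbf C}\setminus\Omega
$$
which fixes each point of $\partial\Omega$, and which on $\Omega\setminus E$ is sense-reversing and quasiconformal with $|\partial r|\le q|\db r|$. Let $\capa E$ be the infimum of $\int_\Omega|\nabla v|^2$ over $v\in C_c^\infty(\Omega)$ with $v\ge1$ on $E$. We define
$$
\kappa(q)=\inf\{\capa E\mid\text{there is a $q$-reflection off }E\}.
$$
This is a non-increasing function of $q$. In \S3 we prove:

\begin{thmA}
There is an absolute constant $C_0$ such that, for $0\le q<1$ and $0<\ve\le1$,
$$
N(q+\ve)\le C_0\,\kappa(q)\log\frac{2+\kappa(q)}{\ve}.
$$
\end{thmA}

If there is a $q$-reflection with $E=\emptyset$, this says $\lambda_1\le q$, which is Ahlfors' inequality \cite{Ah}. In \S4 we prove the converse, and so answer (Q1):

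\begin{thmB}
Suppose that $\Omega$ is not a disc. There is $C=C(\Omega)$ such that, for all small $\ve>0$,
$$
C^{-1}N(2\ve)\le\kappa(\ve)\log\frac1\ve\le C\,N(\ve/C).
$$
\end{thmB}

No regular behavior of $N$ is assumed. The theorem covers polynomial, exponential, intermediate and oscillating rates of decay. Since $\kappa$ is monotone, it also forces each eigenvalue to bound all later ones from below:

\begin{thmC}
There is $A=A(\Omega)$ such that $\lambda_k\ge\lambda_j^{Ak/j}$ whenever $1\le j\le k$.
\end{thmC}

The case $j=1$ contains the known fact that $K$ has finite rank only for the disc \cite{Sh}, and it rules out the super-exponential decay asked about in \cite{MR}.

In \S5 we show that this inequality is the only restriction besides polynomial decay. For non-increasing sequences we write $x\approx x'$ if there is an integer $C$ with
$$
x_{Cn}\le Cx'_n\quad\text{and}\quad x'_{Cn}\le Cx_n\qquad\text{for all }n .
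$$
This is the usual equivalence for singular values: it means that the corresponding compact operators generate the same two-sided ideal. Our answer to (Q2) is:

\begin{thmD}
For a non-increasing sequence $\mu=(\mu_n)$ of positive numbers the following are equivalent.
\begin{itemize}
\item[(i)] $\mu\approx(\lambda_n)$ for some region bounded by a Lyapunov curve.
\item[(ii)] $\mu\approx(\alpha_n)$ for some region bounded by a Lyapunov curve.
\item[(iii)] $\mu_n=O(n^{-a})$ for some $a>0$, and there are $A$ and $j_0$ such that
\begin{equation}\label{G}
\frac1k\log\frac1{\mu_k}\le\frac Aj\log\frac1{\mu_j}\qquad(j_0\le j\le k).
\end{equation}
\end{itemize}
If (iii) holds, a single region serves for (i) and (ii), and its boundary can be taken of class $C^{1+s}$ for every $s<a$. It can be taken $C^\infty$ if $\mu_n$ decays faster than every power.
\end{thmD}

The restriction (\ref{G}) is a nonlinear effect. To first order at the disc, $K$ is a weighted Hankel matrix, which may have any finite rank.

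We close with some comparisons. Theorem \ref{weyl} plays the part of Weyl's law, with a capacity in place of the volume, although it gives only the order of growth. Theorem \ref{growth} resembles the bounds on ratios of Laplace eigenvalues. The link between capacity and exponentially small singular values is classical for restriction and composition operators \cite{Wi, LQR}, and \S3 is a non-asymptotic form of that idea. The main work is in \S4, where a reflection has to be built from the eigenvalues alone. There we use the theorem of Adamyan, Arov and Krein, a quantitative version of an argument of Flanders \cite{Fl} on spaces of matrices of bounded rank, and the Ahlfors--Weill extension.

\section{Double layer potentials on the unit circle}

Let $\D$ be the unit disc and $\T$ the unit circle, and write $y=1-|z|$ for $z\in\D$. Constants $C,c>0$ may depend on $\Omega$, while $C_0$ is absolute. All may change from line to line. We write $s_n$ for singular values, $\|\cdot\|_p$ for the norm of $L^p(\T)$ with normalized measure, and $H^p$, $A^p$ for the Hardy and Bergman spaces. Integrals over plane sets are taken with respect to area.

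\subsection{Conformal welding}

Let $\Phi:\D\to\Omega$ be conformal and $\Psi:\D\to\hat{\mathbf C}\setminus\overline\Omega$ anticonformal. By the Kellogg--Warschawski theorem, $h=\Psi^{-1}\circ\Phi$ is a sense-preserving $C^{1,\theta}$ diffeomorphism of $\T$.

A \emph{$q$-extension} of a homeomorphism $k$ of $\T$ \emph{off} a compact set $E\subset\D$ is a continuous injective map $R:\overline\D\setminus E\to\overline\D$ which equals $k$ on $\T$ and is quasiconformal on $\D\setminus E$ with $|\db R|\le q|\partial R|$. The formula $R=\Psi^{-1}\circ r\circ\Phi$ identifies $q$-reflections with $q$-extensions of $h$. Capacity is conformally invariant, so we compute $\kappa$ in $\D$. As usual, continuous test functions in $W^{1,2}_0(\D)$ may be used for the capacity.

For $u=\sum u_jz^j$ on $\T$ put
$$
\|u\|^2=\sum|j||u_j|^2,\qquad\|u\|_*^2=\|u\|^2+\|u\|_2^2 .
$$
Let $P_+$ and $P_-$ be the projections on the strictly positive and strictly negative frequencies, and $J=P_+-P_-$. The range of $P_+$ in $H^{1/2}(\T)$ is the Dirichlet space $\cD$.

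Let $k$ be the boundary map of a quasiconformal self-map of $\D$ with dilatation at most $q$. Then $V_ku=u\circ k$ is invertible on $H^{1/2}(\T)/\mathbf C$, with $\|V_k\|^2\le(1+q)/(1-q)$ and $V_k^*JV_k=J$ (See \cite{NS}). Put
$$
B_k=P_-V_kP_+,\qquad\sigma_n(k)=s_n(B_k).
$$
From $V_k^{-1}=JV_k^*J$ and $V_{k_1\circ k_2}=V_{k_2}(P_++P_-)V_{k_1}$ we get
\begin{equation}\label{group}
\sigma_n(k^{-1})=\sigma_n(k),\qquad
\sigma_{m+n+1}(k_1\circ k_2)\le\|V_{k_2}\|\sigma_{m+1}(k_1)+\|V_{k_1}\|\sigma_{n+1}(k_2).
\end{equation}

\begin{lemma}\label{sigma}
$\sigma_n(h)=\lambda_n(1-\lambda_n^2)^{-1/2}$.
\end{lemma}
\begin{proof}
Let $D_i$ and $D_e$ be the Dirichlet integrals of the interior and exterior harmonic extensions. On $H^{1/2}(\partial\Omega)/\mathbf C$, normed by $D_i+D_e$, the operator $K$ is compact and self-adjoint with quadratic form $D_i-D_e$. Its non-zero eigenvalues there are the non-zero numbers $\pm\lambda_n$ (See \cite{KPS} and \cite[Appendix]{FKM}). So they are the non-zero eigenvalues of $\tilde K=(\Lambda-1)(\Lambda+1)^{-1}$, where $\Lambda=V_h^*V_h$. Since $J\Lambda J=\Lambda^{-1}$, we have $J\tilde KJ=-\tilde K$ and
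$$
B_h^*B_h=\tfrac12P_+(\Lambda-1)P_+=\tfrac14P_+(\Lambda+\Lambda^{-1}-2)P_+=P_+\tilde K^2(1-\tilde K^2)^{-1}P_+ .
$$
As $J$ exchanges the eigenspaces of $\tilde K$ for $\pm\lambda$, their sum meets $\cD$ in half of its dimension.
\end{proof}

We shall often use two elementary facts. If $u\in W^{1,2}(\D)$ and $F\in\cD$, then
\begin{equation}\label{stokes}
[u,F]:=\frac1{2\pi i}\int_\T u\,dF=\frac1\pi\int_\D F'\,\db u,
\qquad\|P_-u\|=\sup_{\|F\|=1}|[u,F]| .
\end{equation}
If $R$ is a $q$-extension off $E$, $G\in\cD$ and $u=G\circ R$, a change of variables gives
\begin{equation}\label{energy}
|\db u|\le q|\partial u|,\qquad\int_{\D\setminus E}|\partial u|^2\le\frac{\pi\|G\|^2}{1-q^2}.
\end{equation}

\subsection{Almost holomorphic extensions}

For $u\in L^1(\T)$ define
$$
\cP u(z)=\frac1{2\pi}\int_\T\frac{1-|z|^2}{|\zeta-z|^2}\cdot\frac{1-|z|^2}{1-\bar z\zeta}\,u(\zeta)\,|d\zeta| .
$$
Poisson's formula shows that $\cP u=u$ for $u\in H^1$. The derivatives of order $j\le2$ of the kernel are bounded by $C_0y^{2-j}|\zeta-z|^{-3}$. Hence
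\begin{equation}\label{kernel}
|\nabla^j\cP u(z)|\le C_0y^{-1-j}\|u\|_1,\qquad|\cP u(z)|\le C_0y^{-1/2}\|u\|_2 .
\end{equation}
The next lemma is a variant of Dyn'kin's pseudoanalytic extension. We write $h'=dh/d\zeta$ along $\T$.

\begin{lemma}\label{collar}
Let $b$ be a finite Blaschke product and $R=\cP(bh)/b$. If $0<\eta\le1$ and $\rho^\theta\le c\eta^2$, then on $\{y\le\rho,\ |b|\ge\eta\}$ the map $R$ is injective, has boundary values $h$, and satisfies
$$
cy\le1-|R|\le Cy,\qquad|\partial R|\ge c,\qquad|\db R|\le Cy^\theta\eta^{-2}.
$$
The constants do not depend on $b$.
\end{lemma}
\begin{proof}
Fix $z=(1-y)\zeta$ and let $\ell(\xi)=h(\zeta)+h'(\zeta)(\xi-\zeta)$. Then $|h(\xi)-\ell(\xi)|\le C|\xi-\zeta|^{1+\theta}$ on $\T$, and $R-\ell=\cP(b(h-\ell))/b$. We have $\zeta h'(\zeta)=|h'(\zeta)|h(\zeta)$ and $|b'(z)|\le1/y$. So the kernel bounds give
\begin{align}
|R(z)-h(\zeta)(1-y|h'(\zeta)|)|&\le Cy^{1+\theta}|b(z)|^{-1},\label{c0}\\
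|\partial R(z)-h'(\zeta)|+|\db R(z)|&\le Cy^\theta|b(z)|^{-2}.\label{c1}
\end{align}
Only injectivity remains. Suppose that $R(z)=R(z_1)$ and $1-|z_1|\le y$. Comparing arguments and then moduli in (\ref{c0}), we find $|z-z_1|\le Cy^{1+\theta}/\eta\le\eta y/4$. Thus $|b|\ge\eta/2$ on the segment from $z$ to $z_1$. By (\ref{c1}), the derivative of $R$ on this segment is within $|h'(\zeta)|/2$ of multiplication by $h'(\zeta)$. Hence $z=z_1$.
\end{proof}

\begin{corollary}\label{smooth}
We have $\kappa(q)\le Cq^{-1/\theta}$. If $G\in\cD$ has only frequencies greater than $L$, then $\|B_hG\|\le CL^{-\theta}\|G\|$. In particular $\lambda_n=O(n^{-\theta})$.
\end{corollary}
\begin{proof}
Take $b=1$. The first claim follows from $\capa\{|z|\le1-\rho\}\le2\pi/\rho$. For the second apply (\ref{stokes}) to $u=\chi\cdot G\circ R$. Here $\chi$ is a fixed cutoff which equals $1$ near $\T$ and is supported in a thin collar. The term containing $\db\chi$ is exponentially small in $L$. The square integral of the other term is at most $C\int_\D|G'|^2y^{2\theta}\le CL^{-2\theta}\|G\|^2$.
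\end{proof}

\subsection{Blaschke products}

Let $b$ be a Blaschke product of degree $n$ and $0<\eta<1$. Since $b$ covers $\D$ exactly $n$ times, the function $\chi=\min(1,\log|b|/\log\eta)$ satisfies
\begin{equation}\label{capb}
\capa\{|b|\le\eta\}\le\int_\D|\nabla\chi|^2=\frac{2\pi n}{\log(1/\eta)}.
\end{equation}
We also use Hardy's inequality $\int_\D v^2y^{-2}\le4\int_\D|\nabla v|^2$ for $v\in W^{1,2}_0(\D)$.

\begin{lemma}\label{fill}
There is a Blaschke product $b^\sharp$, divisible by $b$ and of degree at most $C_0n$, such that $\|f/b\|_{A^p}\le4\|f\|_{A^p}$ for $f\in b^\sharp A^p$ and $p=1,2$.
\end{lemma}
\begin{proof}
Let $\Delta(a,r)$ denote pseudo-hyperbolic discs. Choose a maximal $\frac14$-separated set $\{a_j\}$ in $S=\{|b|\le\frac12\}$. The discs $\Delta(a_j,\frac18)$ are disjoint, and they lie in $\{|b|\le\frac23\}$ by Schwarz's lemma. By (\ref{capb}) and Hardy's inequality, the integral of $y^{-2}$ over that set is at most $C_0n$. So there are at most $C_0n$ points.

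The discs $\Delta(a_j,\frac14)$ cover $S$, and the discs $\Delta(a_j,\frac34)$ have bounded overlap. If $F$ vanishes to order $l$ at $a_j$, then
$$
\int_{\Delta(a_j,1/4)}|F|^p\le C_02^{-l}\int_{\Delta(a_j,3/4)}|F|^p .
$$
Form $b^\sharp$ by adding to $b$ a zero of order $l$ at each $a_j$, where $l$ is a large absolute constant. Then $F=f/b$ satisfies $\int_S|F|^p\le\frac12\int_\D|F|^p$. Therefore $\int_\D|F|^p\le2\int_{\D\setminus S}|F|^p\le2^{p+1}\int_\D|f|^p$.
\end{proof}

A \emph{Hankel form} is a bounded bilinear form with $H(zf_1,f_2)=H(f_1,zf_2)$. We need the theorem of Adamyan, Arov and Krein together with its vector version, due to Treil.

\begin{theorem}[{See \cite[Chapter 4]{Pe}}]\label{aak}
Let $H$ be a Hankel form on $H^2$ or on the vector valued space $H^2(\ell^2)$. For each $n$ there is a Blaschke product $b$ of degree at most $n$ such that $(f_1,f_2)\mapsto H(bf_1,f_2)$ has norm at most $s_{n+1}(H)$.
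\end{theorem}

The usual statement is that $H$ lies within $s_{n+1}(H)$ of a Hankel form of rank at most $n$. The kernel of that form is shift invariant and has codimension at most $n$. By the Cayley--Hamilton theorem it contains all multiples of such a $b$.

\section{Ahlfors' inequality for higher eigenvalues}

We begin with an example which shows what to expect.

\begin{example}[The ellipse]
Let $\Omega=\{\cosh(\xi+i\varphi)\mid0\le\xi<\xi_0\}$. The map $\xi\mapsto2\xi_0-\xi$ is a $0$-reflection off $E=[-1,1]$, and $\capa E=2\pi/\xi_0$. The eigenvalues are $\lambda_n=e^{-2n\xi_0}$ (See \cite{MS}). Thus $N(\ve)\sim(4\pi)^{-1}\capa E\cdot\log(1/\ve)$.
\end{example}

\begin{theorem}\label{ahlfors}
For $0\le q<1$ and $0<\ve\le1$,
$$
N(q+\ve)\le C_0\,\kappa(q)\log\frac{2+\kappa(q)}{\ve}.
$$
\end{theorem}

We first show that a few linear conditions make a holomorphic function small on a set of given capacity.

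\begin{lemma}\label{fekete}
Let $v\in C_c^\infty(\D)$ be real, $\int|\nabla v|^2\le\omega$, $\Sigma=\{v\ge\frac12\}$ and $0<r\le\frac12$. There is a subspace of $A^2$ of codimension at most $C_0\omega\log(2/r)$ on which
$$
\|f\|_{L^2(\Sigma)}\le C_0r\sqrt\omega\,\|f\|_{A^2}.
$$
\end{lemma}
\begin{proof}
Let $m_z$ be the uniform probability measure on the circle with center $z$ and radius $ry$, and let $v_r(z)=\int v\,dm_z$. For $|\xi|\le1$ the map $z\mapsto z+r\xi y$ is injective with Jacobian at least $\frac12$. Integrating $\nabla v$ along radii therefore gives $\int|v-v_r|^2y^{-2}\le2r^2\omega$. Put $\Sigma_1=\Sigma\cap\{v_r\ge\frac14\}$. Using also Hardy's inequality, we obtain
\begin{equation}\label{areas}
\int_{\Sigma\setminus\Sigma_1}y^{-2}\le32r^2\omega,\qquad\int_\Sigma y^{-2}\le16\omega .
\end{equation}

Let $n=\lfloor6\omega\log(2/r)\rfloor$. We claim that some Blaschke product $b$ of degree at most $n$ satisfies $|b|\le r$ on $\Sigma_1$. We may assume that $\Sigma_1$ has more than $n$ points. Let $g(z,a)=\log|(1-\bar az)/(z-a)|$, and choose Fekete points $z_0,\dots,z_n\in\Sigma_1$ minimizing $I=\sum_{j\ne l}g(z_j,z_l)$. By superharmonicity, the Green energy of $m=\sum m_{z_j}$ is at most $I+(n+1)\log(2/r)$. Hence
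$$
\frac{(n+1)^2}{16}\le\Big(\int v\,dm\Big)^2\le\frac\omega{2\pi}\Big(I+(n+1)\log\frac2r\Big),
$$
and so $I\ge(n+1)\log(1/r)$. After relabeling, $\sum_{l\ge1}g(z_0,z_l)\ge\log(1/r)$. By minimality the same holds with any $z\in\Sigma_1$ in place of $z_0$. The zeros $z_1,\dots,z_n$ prove the claim.

Now (\ref{areas}) gives $\int_\Sigma|b|^2y^{-2}\le48r^2\omega$. For $f\in b^\sharp A^2$, Lemma \ref{fill} and the mean value inequality give $|f(z)|\le C_0|b(z)|y^{-1}\|f\|_{A^2}$. So $b^\sharp A^2$ is the required subspace.
\end{proof}

\begin{proposition}\label{upper}
Suppose that a $C^1$ diffeomorphism $k$ of $\T$ has a $q$-extension $R$ off $E$, and that $\capa E<\omega$. For $0<\ve\le1$ there is $n\le C_0\omega\log((2+\omega)/\ve)$ such that
$$
\sigma_{n+1}(k)\le(q+\ve)(1-q^2)^{-1/2}.
$$
\end{proposition}
\begin{proof}
Take $v$ as in Lemma \ref{fekete} with $v\ge1$ on $E$. Let $F,G\in\cD$ be polynomials and $u=G\circ R$. For almost every $s\in(\frac12,1)$ the set $\{v=s\}$ consists of finitely many smooth closed curves on which $u$ is absolutely continuous. With the suitable orientation, Stokes' formula gives
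$$
[G\circ k,F]=\frac1\pi\int_{\{v<s\}}F'\,\db u+\frac1{2\pi i}\int_{\{v=s\}}u\,dF .
$$
On each closed curve we may subtract a constant from $u$. So the last integral is at most $\int_{\{v=s\}}|du|\cdot\int_{\{v=s\}}|dF|$ in modulus. By the coarea formula we can choose $s$ such that
$$
\int_{\{v=s\}}|du|\le6\sqrt\omega\,\|\nabla u\|_{L^2(\D\setminus E)},\qquad
\int_{\{v=s\}}|dF|\le6\sqrt\omega\,\|F'\|_{L^2(\Sigma)} .
$$
With (\ref{energy}) this yields
$$
|[G\circ k,F]|\le(1-q^2)^{-1/2}\big(q\|F\|+C_0\omega\|F'\|_{L^2(\Sigma)}\big)\|G\| .
$$
By density this holds for all $F,G\in\cD$. Restrict $F'$ to the subspace of Lemma \ref{fekete}, with $r$ a small absolute multiple of $\ve(2+\omega)^{-3/2}$, and apply the min-max principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ahlfors}]
Take $k=h$ and $\omega>\kappa(q)$. By Lemma \ref{sigma}, the conclusion of Proposition \ref{upper} implies $\lambda_{n+1}\le q+\ve$. Let $\omega$ decrease to $\kappa(q)$.
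\end{proof}

\section{Construction of reflections from eigenvalues}

In this section $\Omega$ is not a disc, $\ve$ is small and $t=\log(1/\ve)$. In particular $N(\ve)\ge1$.

\begin{theorem}\label{weyl}
For all small $\ve>0$,
$$
C^{-1}N(2\ve)\le\kappa(\ve)\log\frac1\ve\le C\,N(\ve/C).
$$
\end{theorem}

The second inequality takes three steps. In \S4.1 we show that the functions $G\circ h$, $G\in\cD$, are all nearly meromorphic with one common denominator. In \S4.2 we use this to construct an $\ve^\gamma$-extension of $h$ for a small $\gamma>0$. In \S4.3 we reduce the dilatation to $C\ve$.

\subsection{A common denominator}

In a linear space of matrices, every element maps the kernel of an element of maximal rank into its range \cite{Fl}. We obtain a stable form of this fact by maximizing a determinant instead of the rank.

\begin{lemma}\label{flanders}
Let $\xi\mapsto H_\xi$ be a linear map from a finite dimensional complex Hilbert space to the Hilbert--Schmidt Hankel forms on $H^2$. Suppose that
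$$
\|H_\xi\|\le C_1,\qquad\sum_{j>n}s_j(H_\xi)^2\le\delta^2\qquad(|\xi|\le1).
$$
Put $\Theta=2+n\log(1+C_1^2/\delta^2)$. Then there is a Blaschke product $b$ of degree at most $n$ such that, for all $\xi$,
$$
|H_\xi(bf_1,bf_2)|\le2\delta\sqrt\Theta\,|\xi|\,\|f_1\|_2\|f_2\|_2 .
$$
\end{lemma}
\begin{proof}
Identify the forms with their symmetric matrices. The function
$$
\log\det(1+\delta^{-2}H_\xi^*H_\xi)-\Theta|\xi|^2
$$
vanishes at $0$ and is negative on the unit sphere. So it has a local maximum at some $\xi_0$ with $|\xi_0|<1$. Put $T=H_{\xi_0}/\delta$ and $S=H_\xi/\delta$. Applying $\partial_s\db_s$ at $s=0$ along the complex line $\xi_0+s\xi$, we obtain
$$
\operatorname{tr}\big[(1+T^*T)^{-1}S^*(1+TT^*)^{-1}S\big]\le\Theta|\xi|^2 .
$$
Thus $(1+TT^*)^{-1/2}S(1+T^*T)^{-1/2}$ has norm at most $\sqrt\Theta|\xi|$. Since $T$ is symmetric, it follows that
$$
|S(x_1,x_2)|\le\sqrt\Theta\,|\xi|\prod_{j=1,2}\big(\|x_j\|_2^2+\|Tx_j\|_2^2\big)^{1/2}.
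$$
As $s_{n+1}(T)\le1$, Theorem \ref{aak} gives $b$ with $\|Tx\|_2\le\|x\|_2$ on $bH^2$. Take $x_j=bf_j$.
\end{proof}

\begin{proposition}\label{denominator}
Suppose that $m=N(\ve)\le\ve^{-1/12}$. There is a Blaschke product $b$ of degree at most $4m+2$ such that
$$
\|P_-(b\cdot G\circ h)\|_2\le\ve^{\theta/10}\|G\|\qquad(G\in\cD+\mathbf C).
$$
The same holds for $h^{-1}$, with another Blaschke product.
\end{proposition}
\begin{proof}
Put $L=\lceil\ve^{-1/6}\rceil$ and $M=\lceil\ve^{-2/3}\rceil$. Let $G\in\cD$ be a polynomial of degree at most $L$ with $\|G\|\le1$. Then $G$ and $g=G\circ h$ have $C^1$ norms at most $CL$. Consider the Hankel form
$$
H_G(f_1,f_2)=\frac1{2\pi i}\int_\T gf_1f_2\,dz .
$$
Its matrix is $(g_{-j-l-1})_{j,l\ge0}$, and its Hilbert--Schmidt norm is $\|P_-g\|\le C$.

By Lemma \ref{sigma} and (\ref{group}) there is a subspace $Z\subset\cD$ of codimension at most $m$ on which $\|P_-(F\circ h^{-1})\|\le C\ve\|F\|$. For $F_1,F_2\in Z$ put $u_j=F_j\circ h^{-1}$ and $e_j=P_-u_j$. We change variables by $h$. Since the pairing $[\cdot,\cdot]$ of two holomorphic functions vanishes,
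$$
H_G(F_1,F_2')=[Gu_1,u_2]=[Ge_1,u_2]+[G(u_1-e_1),e_2].
$$
We have $|[u,u']|\le\|u\|\|u'\|$ for any two functions $u,u'$, and $\|Gu\|\le CL\|u\|_*$. Therefore
$$
|H_G(F_1,F_2')|\le CL\ve\|F_1\|\|F_2\| .
$$
If $\deg F_1<M$, the right side is at most $CL\sqrt M\ve\|F_1\|_2\|F_2'\|_2$. So the leading $M\times M$ block of $H_G$ is the sum of a matrix of rank at most $2m+1$ and a matrix of norm at most $CL\sqrt M\ve$. The latter has Hilbert--Schmidt norm at most $CLM\ve$. The entries outside the block have square sum at most $\sum_{j>M}j|g_{-j}|^2\le CL^2/M$. Consequently
$$
\sum_{j>2m+1}s_j(H_G)^2\le(C\ve^{1/6})^2 .
$$

Apply Lemma \ref{flanders} to $G\mapsto H_G$, let $b$ be the square of the resulting Blaschke product, and take $f_2=1$. For polynomials of degree at most $L$ we get
$$
\|P_-(bg)\|_2\le C\ve^{1/6}\sqrt{mt}\,\|G\|\le C\ve^{1/8}\sqrt t\,\|G\| .
$$
If $G$ has only frequencies greater than $L$, then $\|P_-(bg)\|_2\le\|P_-g\|_2\le C\ve^{\theta/6}\|G\|$ by Corollary \ref{smooth}. Constants contribute nothing. Adding the two bounds proves the claim. We used only the numbers $\sigma_n(h)$ and the regularity of $h$, so the proof applies to $h^{-1}$.
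\end{proof}

\subsection{A first reflection}

\begin{proposition}\label{first}
There is $0<\gamma<1$ such that $\kappa(\ve^\gamma)\le CN(\ve)/t$ for all small $\ve$.
\end{proposition}
\begin{proof}
Put
$$
m=N(\ve),\qquad\delta=\ve^{\theta/10},\qquad\rho=\delta^{1/p_0},\qquad\eta=\rho^{\theta/4}.
$$
Below, $p$ stands for finitely many absolute exponents which do not depend on $p_0$. We fix $p_0\ge2$ so large that $\sqrt\delta\rho^{-p}\le\rho$ for all of them. We write $O_*$ for a quantity bounded by $C\delta\rho^{-p}$. It is enough to prove that $\kappa(C\rho^{\theta/2})\le Cm/t$.

If $m>1/\rho$, Corollary \ref{smooth} gives $\kappa(\rho^{\theta/2})\le C\rho^{-1/2}\le Cm/t$. So assume that $m\le1/\rho$. Proposition \ref{denominator} then gives Blaschke products $b_1$ for $h$ and $b_2$ for $h^{-1}$. For a function $G(w)$ in $\cD+\mathbf C$ define
$$
\widetilde G=\cP(b_1\cdot G\circ h)/b_1,\qquad R=\widetilde w=\cP(b_1h)/b_1 .
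$$
Note that $\widetilde1=1$. In Steps 1--3 the point $z$ lies in
$$
U_1=\{y\ge\rho^2,\ |b_1|\ge\eta/2\}.
$$
By (\ref{kernel}), the first and second derivatives of $R$ are at most $C\rho^{-p}$ on $U_1$. Also $\db R=O_*$ there, because $b_1h$ is within $\delta$ of $H^2$.

\medskip
\emph{Step 1: evaluation at $z$ is almost multiplicative.}
Let $g=G\circ h$. Write the three functions $b_1h$, $b_1g$, $b_1hg$ as $a_j+e_j$ $(j=1,2,3)$, where $e_j$ is the image under $P_-$. Then $\|e_1\|_2\le\delta$ and $\|e_2\|_2+\|e_3\|_2\le C\delta\|G\|_*$. The function
$$
b_1a_3-a_1a_2=a_1e_2+b_1ge_1-b_1e_3
$$
belongs to $H^1$ and has norm at most $C\delta\|G\|_*$. Evaluate it at $z$, use (\ref{kernel}), and divide by $b_1(z)^2$. This gives
\begin{equation}\label{mult}
\widetilde{wG}(z)=R(z)\widetilde G(z)+O_*\|G\|_* .
\end{equation}

\emph{Step 2: $R$ maps into the disc.} We claim that
\begin{equation}\label{inside}
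1-|R(z)|\ge d:=c_1\eta^2y
\end{equation}
for a small constant $c_1$. Note that $d\ge c_1\rho^3$. If the claim fails, there is $w_1$ with $|w_1|\ge1+d$ and $|w_1-R(z)|\le2d$. The function $G=1/(w_1-w)$ satisfies $\|G\|_2\le d^{-1/2}$ and $\|G\|_*\le C/d$. By (\ref{mult}) and (\ref{kernel}),
$$
1=(w_1-R(z))\widetilde G(z)+O_*,\qquad
|(w_1-R(z))\widetilde G(z)|\le\frac{C\sqrt d}{\eta\sqrt y}=C\sqrt{c_1}.
$$
This is impossible if first $c_1$ and then $\ve$ are small.

\medskip
\emph{Step 3: an approximate left inverse.}
Let $w_0=R(z)$ and write $G=G(w_0)+(w-w_0)G_1$. The backward shift is a contraction for $\|\cdot\|_*$, so $\|G_1\|_*\le\|G\|_*/d$. Applying (\ref{mult}) to $G_1$, we find
\begin{equation}\label{comp}
\widetilde G(z)=G(R(z))+O_*\|G\|_* .
\end{equation}
Write $b_2\cdot h^{-1}=a+e$ with $a\in H^2$ and $e=P_-(b_2\cdot h^{-1})$, where $h^{-1}$ is the inverse map. Then $\|e\|_2\le\delta$ and $\|a\|_2\le1$. Since $\|b_2\|^2=\deg b_2$, we have $\|a\|_*+\|b_2\|_*\le C/\rho$.

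Put $u=b_1\cdot b_2\circ h$. On $\T$ we have $\zeta u=b_1\cdot a\circ h+b_1\cdot e\circ h$. As $u$ is within $O_*$ of $H^2$, we also have $\cP(\zeta u)(z)=z\cP u(z)+O_*$. Hence $z\widetilde{b_2}(z)=\widetilde a(z)+O_*$. With $S=a/b_2$, formula (\ref{comp}) now gives
\begin{equation}\label{inverse}
S(R(z))=z+O_*\qquad\text{if }z\in U_1\text{ and }|b_2(R(z))|\ge\eta/2 .
\end{equation}

\emph{Step 4: dilatation and injectivity.}
Lemma \ref{collar} applies on $\{y\le\rho,\ |b_1|\ge\eta/2\}$, since $\rho^\theta=\eta^4$. Together with (\ref{inside}), it shows that $R$ maps $\{z\in\D\mid|b_1|\ge\eta/2\}$ into $\D$. Define
$$
U=\{z\in\D\mid|b_1(z)|>\eta,\ |b_2(R(z))|>\eta\},\qquad E=\D\setminus U .
$$
The set $E$ is compact. On $U\cap\{y\le\rho\}$ the map $R$ is injective with dilatation at most $C\rho^{\theta/2}$.

Let $z_0\in U$ with $1-|z_0|\ge2\rho^2$. By the derivative bounds and (\ref{inside}), the hypotheses of (\ref{inverse}) hold on the disc $|z-z_0|\le\sqrt\delta$. On its image, the first and second derivatives of $S$ are at most $C\rho^{-p}$. Taylor's formula with step $\sqrt\delta$ then shows that the derivative of $S\circ R$ at $z_0$ is within $C\sqrt\delta\rho^{-p}$ of the identity. Therefore
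$$
\big||\partial R(z_0)|-|\db R(z_0)|\big|\ge c\rho^p .
$$
As $\db R=O_*$, the dilatation at $z_0$ is $O_*$. Suppose that $z\in U$, $y\ge2\rho^2$ and $R(z)=R(z_0)$. Then $z-z_0=O_*$ by (\ref{inverse}), while Taylor's formula gives $c\rho^p|z-z_0|\le C\rho^{-p}|z-z_0|^2$. Hence $z=z_0$.

Finally, on $U$ we have $1-|R|\le C\rho^2$ where $y<2\rho^2$, and $1-|R|\ge c_1\eta^2\rho$ where $y>\rho$. These two parts of $U$ have disjoint images, because $\rho/\eta^2\to0$. So $R$ is injective on $U$, and it is a $C\rho^{\theta/2}$-extension of $h$ off $E$.

\medskip
\emph{Step 5: the capacity.}
Let $\chi_j=\min(1,\log|b_j|/\log\eta)$. The function which equals $\max(\chi_1,\chi_2\circ R)$ on $U$ and $1$ on $E$ is locally Lipschitz and tends to $0$ at $\T$. Since $R$ is injective on $U$ with small dilatation, (\ref{capb}) gives
$$
\capa E\le\int_\D|\nabla\chi_1|^2+2\int_\D|\nabla\chi_2|^2\le\frac{Cm}{\log(1/\eta)}\le\frac{Cm}t .
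$$
This proves the proposition.
\end{proof}

\subsection{Reduction of the dilatation}

We first treat the linearized problem.

\begin{lemma}\label{linear}
Let $\mu\in L^\infty(\D)$ with $|\mu|\le q$. Suppose that the form $\int\mu f_1f_2$ on $A^2$ has $s_{n+1}\le\delta$. For $0<\eta<\frac14$ there are a compact set $E_1\subset\D$ and a function $\nu$ supported in $E_1$ such that
$$
\capa E_1\le\frac{C_0n}{\log(1/\eta)},\qquad|\nu|\le\frac{C_0(q+\delta)}{\eta^2},\qquad
\Big|\int(\mu-\nu)f\Big|\le C_0\delta\|f\|_{A^1}\quad(f\in A^1).
$$
\end{lemma}
\begin{proof}
We have $(1-z\bar w)^{-2}=(1-z\bar w)^{-1}\sum_jz^j\bar w^j$. So $(x_j)\mapsto\sum z^jx_j(z)$ is a constant multiple of a co-isometry from $H^2(\ell^2)$ onto $A^2$. It commutes with multiplication by $z$. We pull the form back by this map and apply Theorem \ref{aak}. This gives $b$ of degree at most $n$ with
$$
\Big|\int\mu bf_1f_2\Big|\le\delta\|f_1\|_{A^2}\|f_2\|_{A^2}.
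$$
Every $f\in A^1$ has the representation $f(z)=\frac3\pi\int_\D f(w)(1-|w|^2)^2(1-z\bar w)^{-4}$. Taking $f_1=f_2=(1-z\bar w)^{-2}$ and integrating in $w$, we obtain $|\int\mu bf|\le3\delta\|f\|_{A^1}$. By Lemma \ref{fill},
\begin{equation}\label{ideal}
\Big|\int\mu f\Big|\le12\delta\|f\|_{A^1}\qquad(f\in b^\sharp A^1).
\end{equation}

Put $E_1=\{|b^\sharp|\le2\eta\}$. Its capacity is bounded by (\ref{capb}). Let $\chi$ be the function $2-|b^\sharp|/\eta$ truncated to $[0,1]$, so that $|\nabla\chi|\le(\eta y)^{-1}$. For $f\in A^1$ put $g=f\,\db\chi/b^\sharp$ and
$$
u(z)=\frac1\pi\int_\D\Big(\frac{1-|w|^2}{1-z\bar w}\Big)^2\frac{g(w)}{z-w}\,d^2w .
$$
Then $\db u=g$ and $\|u\|_{L^1(\D)}\le C_0\int|g|y\le C_0\eta^{-2}\|f\|_{L^1(E_1)}$. The function $f_0=\chi f-b^\sharp u$ is holomorphic, with $\|f_0\|_{A^1}\le C_0\eta^{-2}\|f\|_{L^1(E_1)}$. Moreover $f-f_0\in b^\sharp A^1$. So (\ref{ideal}) gives
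$$
\Big|\int\mu f\Big|\le12\delta\|f\|_{A^1}+C_0(q+\delta)\eta^{-2}\|f\|_{L^1(E_1)} .
$$
The Hahn--Banach theorem, applied to the diagonal copy of $A^1$ in $L^1(\D)\oplus L^1(E_1)$, now yields $\nu$.
\end{proof}

We recall three facts about the Bers embedding (See \cite[Chapters II, III and V]{Le}). For $\|\mu\|_{L^\infty(\D)}<1$ let $W^\mu$ be the quasiconformal self-map of $\D$ with $\db W^\mu=\mu\,\partial W^\mu$ which fixes $1,i,-1$. Take also a quasiconformal map of the sphere with coefficient $\mu$ in $\D$ and $0$ outside. Let $\mathcal S(\mu)$ be its Schwarzian derivative in $|z|>1$, with the norm $\sup(|z|^2-1)^2|\mathcal S(\mu)(z)|$.
\begin{itemize}
\item[(a)] $W^\mu=W^\nu$ on $\T$ if and only if $\mathcal S(\mu)=\mathcal S(\nu)$.
\item[(b)] $\mathcal S$ is holomorphic and bounded by $6$, and $\mathcal S(0)=0$. Its derivative at $0$ sends $\mu$ to $-\frac6\pi\int_\D\mu(w)(w-z)^{-4}d^2w$.
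\item[(c)] (Ahlfors--Weill) If $\varphi=\mathcal S(\mu)$ has norm less than $2$, then $\mathcal S(\mu^\circ)=\varphi$, where $\mu^\circ(z)=-\frac12(1-|z|^2)^2\bar z^{-4}\varphi(1/\bar z)$.
\end{itemize}

\begin{proposition}\label{improve}
If $\ve$ is small and $\ve\le q\le\ve^\gamma$, then
$$
\kappa\big(C(\ve+q^{3/2})\big)\le C\big(\kappa(q)+N(\ve)/t\big).
$$
\end{proposition}
\begin{proof}
Put $\omega=\kappa(q)+1/t$, and take a $q$-extension $R$ of $h$ off a set $E$ with $\capa E<\omega$. Let $\mu=\db R/\partial R$ on $\D\setminus E$ and $\mu=0$ on $E$. Put $W=W^\mu$ and $k=W|_\T$.

The map $R\circ W^{-1}$ is a $0$-extension of $h_0=h\circ k^{-1}$ off $W(E)$, and $\capa W(E)<2\omega$. By Schwarz reflection $h_0$ is an analytic diffeomorphism, so Proposition \ref{upper} applies to it. By Corollary \ref{smooth}, $\log(2+\omega)\le Ct$. Since $k=h_0^{-1}\circ h$, we obtain from (\ref{group})
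$$
\sigma_{n+1}(k)\le C\ve\qquad\text{for some }n\le N(\ve)+C\omega t .
$$

Next we linearize $B_k$. Let $T=P_+V_kP_+$ on $\cD$. The relation $V_k^*JV_k=J$ gives $T^*T=1+B_k^*B_k$ and $T^*=P_+V_k^{-1}P_+$. So $T$ and $T^*$ are bounded below by $1$, and $\|T^{-1}\|\le1$. For $G\in\cD$ let $u=G\circ W$, and let $u_0\in W^{1,2}_0(\D)$ be $u$ minus the harmonic extension of its trace. Then $\partial u_0=\partial u-(TG)'$. The functions $\partial u_0$ and $\db u_0$ have equal norms in $L^2(\D)$, and $\db u_0$ is orthogonal to the antiholomorphic function $\db u-\db u_0$. Hence
$$
\|\partial u-(TG)'\|_{L^2(\D)}\le\|\db u\|_{L^2(\D)}\le Cq\|G\| .
$$
As $\db u=\mu\,\partial u$, formula (\ref{stokes}) gives
$$
\Big|[G\circ k,F]-\frac1\pi\int\mu F'(TG)'\Big|\le Cq^2\|F\|\|G\| .
$$
So Lemma \ref{linear} applies with $\delta=C(\ve+q^2)$. We take $\eta=q^{1/8}$, and obtain $\nu$ and $E_1$ with $|\nu|\le Cq^{3/4}$ and $\capa E_1\le Cn/t$.

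The function $w\mapsto(w-z)^{-4}$ has norm $\pi(|z|^2-1)^{-2}$ in $A^1$. Hence (b) gives
$$
\|\mathcal S(\mu)-\mathcal S(\nu)\|\le C\big(\delta+\sup|\mu|^2+\sup|\nu|^2\big)\le C(\ve+q^{3/2}).
$$
By (c), the map $X=W^{\mu^\circ}\circ(W^{\nu^\circ})^{-1}$ has dilatation at most $C(\ve+q^{3/2})$. By (a), the map $Y=W^{-1}\circ X\circ W^\nu$ is the identity on $\T$. Therefore
$$
R\circ Y=(R\circ W^{-1})\circ X\circ W^\nu
$$
is an extension of $h$ off $E_1\cup Y^{-1}(E)$. The first and last factors are conformal at the points concerned, so the dilatation is at most $C(\ve+q^{3/2})$. Since $Y$ has small dilatation, the capacity of the exceptional set is at most $Cn/t+2\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
The first inequality follows from Theorem \ref{ahlfors} with $q=\ve$, since $\kappa(\ve)\le C\ve^{-1/\theta}$.

For the second, start from $q_0=\ve^\gamma$ and put $q_{j+1}=C(\ve+q_j^{3/2})$, with $C\ge1$ as in Proposition \ref{improve}. Fix $l$ with $\gamma(3/2)^l\ge1$. For small $\ve$ we have $\ve\le q_j\le\ve^\gamma$ for $j\le l$, and $q_l\le C\ve$. The number $l$ does not depend on $\ve$. So Proposition \ref{first} and $l$ applications of Proposition \ref{improve} give $\kappa(C\ve)\le CN(\ve)/t$. It remains to replace $\ve$ by $\ve/C$.
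\end{proof}

\section{Sequences of eigenvalues and singular values}

\subsection{The restriction on the decay}

\begin{theorem}\label{growth}
There is $A=A(\Omega)$ such that $\lambda_k\ge\lambda_j^{Ak/j}$ whenever $1\le j\le k$.
\end{theorem}

For a non-increasing sequence $\mu_n\to0$ with $\mu_1>0$, put $M_\mu(t)=\sharp\{n\mid\mu_n>e^{-t}\}$. Consider the condition that, for some $A\ge1$,
\begin{equation}\label{Gc}
\frac{M_\mu(s)}s\le A\,\frac{M_\mu(t)}t\qquad(1\le s\le t).
\end{equation}
Since $M_\mu$ is monotone, it suffices to check this when $s$ and $t/s$ are large. It follows that (\ref{Gc}) passes from $\mu$ to $\mu'$ whenever
\begin{equation}\label{coarse}
M_\mu(t)\le CM_{\mu'}(Ct)\quad\text{and}\quad M_{\mu'}(t)\le CM_\mu(Ct)\qquad\text{for large }t .
\end{equation}
For positive sequences, $\mu\approx\mu'$ is equivalent to the stronger form of (\ref{coarse}) in which $Ct$ is replaced by $t+C$.

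\begin{lemma}\label{forms}
Condition (\ref{Gc}) holds if and only if all $\mu_n$ are positive and (\ref{G}) holds. In that case $j_0$ may be any index with $\mu_{j_0}<1$.
\end{lemma}
\begin{proof}
Assume (\ref{Gc}). If $\mu_j>0$, put $s=1+\log^+(1/\mu_j)$. Then $M_\mu(s)\ge j$, so $M_\mu(Ask/j)\ge k$ for $k\ge j$. Thus $\mu_k>e^{-Ask/j}$. This gives positivity and (\ref{G}), with a larger constant.

Conversely, let $s$ be large, $t\ge s$ and $j=M_\mu(s)$. By (\ref{G}), $\mu_k>e^{-t}$ for $j\le k\le jt/(As)$. Hence $M_\mu(t)\ge jt/(2As)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
We may assume that $\Omega$ is not a disc. If $s$ and $t-s$ are large, Theorem \ref{weyl} and the monotonicity of $\kappa$ give
$$
\frac{M_\lambda(s)}s\le C\kappa(e^{-s}/2)\le C\kappa(Ce^{-t})\le C\,\frac{M_\lambda(t)}t .
$$
So (\ref{Gc}) holds. Apply Lemma \ref{forms} with $j_0=1$.
\end{proof}

\begin{lemma}\label{singular}
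We have $\alpha_n=O(n^{-a})$ with $a=\theta^2/3$. If $\Omega$ is not a disc, then $(\alpha_n)$ satisfies (\ref{Gc}).
\end{lemma}
\begin{proof}
Let $\Pi_L$ be the projection on trigonometric polynomials of degree at most $L$ in the arc length. The kernel of $K$ is $O(|x-x'|^{\theta-1})$. Cut it smoothly at distance $r$ from the diagonal. The near part has operator norm $O(r^\theta)$. The far part has $C^\theta$ norm $O(r^{-2})$, so its Fej\'er means of degree $L$ approximate it within $O(r^{-2}L^{-\theta})$. With $r=L^{-\theta/3}$ we get
$$
\|K-\Pi_LK\Pi_L\|_{L^2\to L^2}\le CL^{-a},
$$
which proves the first claim.

On $H^{1/2}(\partial\Omega)$, the operator $K$ is within $Ce^{-s}$ of an operator of rank at most $2M_\lambda(s)+1$. So on $L^2$ it is within $C(\sqrt Le^{-s}+L^{-a})$ of such an operator. Taking $L=\lceil e^s\rceil$ gives $M_\alpha(t)\le CM_\lambda(Ct)$ for large $t$.

Conversely, let $n=M_\lambda(t)$. Weyl's product inequality gives $e^{-nt}\le\alpha_1\cdots\alpha_n$. Hence $\alpha_{\lceil n/2\rceil}\ge e^{-2t}/\alpha_1$, and $M_\lambda(t)\le2M_\alpha(3t)$ for large $t$. Thus (\ref{coarse}) holds for $\lambda$ and $\alpha$.
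\end{proof}

\subsection{Regions with prescribed decay}

\begin{theorem}\label{class}
A non-increasing sequence $\mu$ of positive numbers satisfies $\mu\approx(\lambda_n)$ for some $\Omega$ if and only if $\mu_n=O(n^{-a})$ for some $a>0$ and (\ref{G}) holds. The same is true for $(\alpha_n)$. A single region serves for both, and it can be chosen so that $\partial\Omega$ is of class $C^{1+s}$ whenever $s<a$ and $\mu_n=O(n^{-a})$.
\end{theorem}
\begin{proof}
Necessity follows from Corollary \ref{smooth} and \S5.1. For sufficiency we construct a lacunary conformal map. Write $M=M_\mu$, which satisfies (\ref{Gc}).

\medskip
\emph{Step 1: the region.}
Let $\tau$ be a large absolute constant, and choose $t_1\ge\tau$ with $M(t_1)\ge100$. Given $t_k$, let $t_{k+1}$ be the first of the numbers $t=t_k+\tau,\ t_k+2\tau,\dots$ for which $M(t)/t\ge20M(t_k)/t_k$. If there is none, put $t_{k+1}=\infty$ and stop. Define
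$$
N_k=M(t_k),\qquad\ve_k=e^{-t_k},\qquad\omega_k=\frac{N_k}{t_k},\qquad
f(z)=z+\sum_k\frac{\ve_k}{N_k}z^{1-N_k}.
$$
For $|z|,|\zeta|\ge1$ we have
$$
Q:=\frac{f(z)-f(\zeta)}{z-\zeta}=1-\sum_kq_k,\qquad
q_k=\frac{\ve_k}{N_k}\sum_{j=1}^{N_k-1}z^{-j}\zeta^{j-N_k}.
$$
Since $\sum\ve_k<\frac12$, the map $f$ is injective on $|z|\ge1$ and $f'\ne0$ there. Let $\Omega$ be the region inside $f(\T)$. As $N_k\le Ce^{t_k/a}$, we have $\sum\ve_kN_k^s<\infty$ for $s<a$. So $\partial\Omega$ has the stated regularity.

\medskip
\emph{Step 2: the matrix of $K$.}
Write $X=-\log Q=\sum_{j,l\ge1}x_{jl}z^{-j}\zeta^{-l}$. The Grunsky coefficients $x_{jl}$ are real and symmetric. In the parametrization by $f$, the operator $K$ is integration against $-\frac1\pi d_\zeta\arg(f(\zeta)-f(z))$. This gives the classical formulas (See \cite{Sc}, \cite{JL})
$$
K1=-1,\qquad K\zeta^{\pm l}=-\sum_jl\,x_{jl}\,z^{\mp j}.
$$
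Thus the $\lambda_n$ are the singular values of $(\sqrt{jl}\,x_{jl})$. The $\alpha_n$ are, within constant factors, the number $1$ and the singular values of $(l\,x_{jl})$ taken twice. We let $[X]$ denote either of these two matrices, and use the same notation for other series.

\medskip
\emph{Step 3: estimates.}
For a double series $Y$ let $|Y|_1$ be the sum of the moduli of its coefficients, and $|Y|_0$ the supremum of such sums over single rows and columns. Let $\vartheta$ multiply the coefficient of $z^{-j}\zeta^{-l}$ by $j+l$. It is a derivation. We have
$$
\|[Y]\|\le|\vartheta Y|_0,\qquad|YY'|_0\le|Y|_0|Y'|_1,\qquad|\vartheta q_k|_0\le\ve_k,\qquad|q_k|_1\le\ve_k ,
$$
the first by Schur's test. Put $Q_k=1-\sum_{j\le k}q_j$ and $X_k=-\log Q_k$, with $X_0=0$. Then $\vartheta X_k=Q_k^{-1}\sum_{j\le k}\vartheta q_j$. Expanding $Q_k^{-1}$ and $Q^{-1}$ in geometric series gives
\begin{equation}\label{e1}
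\|[X-X_k]\|\le C_0\ve_{k+1},\qquad\|[X_k-X_{k-1}-q_k]\|\le C_0\ve_1\ve_k .
\end{equation}
Now multiply the coefficients of total degree $n$ by $e^{n/(2\omega_k)}$. For $j\le k$ this replaces $\ve_j$ by at most $\sqrt{\ve_j}$, so $|\vartheta X_k|_0$ stays bounded. The terms of total degree at most $n$ form a matrix of rank less than $n$. Hence
\begin{equation}\label{e2}
s_n([X_k])\le C_0e^{-n/(2\omega_k)}.
\end{equation}

\emph{Step 4: counting.}
Let $M'$ be $M_\lambda$ or $M_\alpha$. Let $t$ be one of the numbers $t_k,\ t_k+\tau,\dots$ with $t<t_{k+1}$. By (\ref{e1}) and (\ref{e2}), at most $2\omega_kt$ singular values of $[X]$ exceed $C_0e^{-t}$. By (\ref{Gc}), $\omega_kt\le AM(t)$. Therefore
$$
M'(t-C)\le CM(t).
$$

The matrix $[q_k]$ is supported on one antidiagonal, and at least $N_k/2$ of its singular values are at least $\ve_k/4$. Since $\omega_k\ge20\omega_{k-1}$, estimate (\ref{e2}) shows that $[X_{k-1}]$ is within $C_0\ve_k^2$ of a matrix of rank less than $N_k/4$. By (\ref{e1}), $[X]-[q_k]$ is within $C_0e^{-\tau}\ve_k$ of the same matrix. So for large $\tau$, at least $N_k/4$ singular values of $[X]$ exceed $\ve_k/5$. Thus $M'(t_k+C)\ge N_k/4$. By \S5.1 the function $M'$ satisfies (\ref{Gc}). Using this and the choice of $t_{k+1}$, we get
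$$
M'(t+C)\ge c\,\omega_kt\ge\frac c{20}M(t).
$$
The numbers $t$ considered run through all of $t_1,\ t_1+\tau,\dots$. By monotonicity the two estimates hold for every large $t$, with a larger $C$. Hence $(\lambda_n)\approx\mu\approx(\alpha_n)$.
\end{proof}

\begin{example}
Each of the following rates occurs:
$$
n^{-a}(\log n)^b\ \ (a>0,\ b\in\mathbf R),\qquad e^{-(\log n)^b}\ \ (b\ge1),\qquad
e^{-n^b}\ \ (0<b\le1),\qquad e^{-n/\log n}.
$$
On the other hand, let $n_1$ be large and $n_{k+1}=\lfloor e^{\sqrt{n_k}}\rfloor$. Put $\mu_n=e^{-\sqrt{n_k}}$ for $n_k<n\le n_{k+1}$. This sequence lies between $e^{-\sqrt n}$ and $1/n$, both of which occur. It does not occur itself, because (\ref{G}) fails for the indices $n_k$ and $n_k+1$.
\end{example}

\begin{remark}
By Theorem \ref{growth}, if $\lambda_n\le e^{-cn}$ for infinitely many $n$, then $\lambda_n\le e^{-cn/A}$ for all $n$.
\end{remark}

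\section{Conclusion}

For every Lyapunov curve other than the circle, the counting function of the eigenvalues is determined, up to constants, by the capacity function $\kappa$. The monotonicity of $\kappa$ restricts the possible decay of eigenvalues and singular values. Every sequence of at least polynomial decay which obeys this restriction occurs, up to the equivalence $\approx$.

We have not described the sequences which occur exactly, term by term. We also do not know whether Theorems \ref{weyl} and \ref{growth} extend to curves which are only $C^1$, or whether the constant in Theorem \ref{growth} can be chosen independently of $\Omega$.

\end{document}
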